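\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{Step}{Step}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rems}[equation]{Remarks}
\newtheorem*{notation}{Notation}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\vol}{vol}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\BB}{\mathbb B}
\newcommand{\EE}{\mathbb E}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fz}{\mathfrak z}
\newcommand{\bg}{\mathbf g}
\newcommand{\bd}{\mathbf d}
\newcommand{\bj}{\mathbf j}
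\newcommand{\bk}{\mathbf k}
\newcommand{\bff}{\mathbf f}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\eps}{\varepsilon}

\title{Quasi-isometries of nilpotent groups with abelian second centre}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is conjectured that quasi-isometric, simply connected, nilpotent Lie groups $G$ and $H$ are isomorphic. We prove this whenever the second centre of $G$ is abelian, with no assumption on the nilpotence class or the asymptotic cone. More generally, for arbitrary $G$, we show that $H$ has a quotient isomorphic to $G/[T,T]$, for some subgroup $T$ of the second centre of $G$. The main step is to find a quasi-isometry that is nearly a homomorphism modulo a normal subgroup of small nilpotence class.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

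D.\,W.\,Morris, J.\,Morris and G.\,Verret \cite{MMV} proved that a finitely generated, torsion-free, nilpotent group is determined by any one of its connected, locally finite Cayley graphs. If the graph is known only up to quasi-isometry, one can hope to recover at most the real Malcev completion of the group. It is a well-known conjecture that this much can be recovered or, more generally, that quasi-isometric, simply connected, nilpotent Lie groups are isomorphic \cite{FM,Cornulier}. We prove the conjecture under one algebraic hypothesis. Recall that the \emph{second centre} $Z_2(G)$ is the preimage of the centre of $G/Z(G)$.

\begin{thm}\label{main}
Let $G$ and $H$ be simply connected, nilpotent Lie groups, and assume $Z_2(G)$ is abelian. If $G$ is quasi-isometric to $H$, then $G\cong H$.
\end{thm}

Since $Z_2(G)$ centralizes $[G,G]$, the hypothesis can fail only if $Z_2(G)$ contains two elements that are linearly independent in $G/[G,G]$.

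\begin{cor}\label{discrete}
Let $\Gamma_1$ and $\Gamma_2$ be finitely generated, torsion-free, nilpotent groups, and assume $Z_2(\Gamma_1)$ is abelian. Then $\Gamma_1$ and $\Gamma_2$ are quasi-isometric if and only if their real Malcev completions are isomorphic.
\end{cor}

\begin{cor}\label{three}
The conjecture is true whenever $\dim G/[G,G]\le3$.
\end{cor}

When the hypothesis on $Z_2(G)$ is dropped, only a central subgroup is lost.

\begin{thm}\label{general}
Let $G$ and $H$ be quasi-isometric, simply connected, nilpotent Lie groups. Then the Lie algebra $\g$ of $G$ has a subspace $U$, such that $\fc=[U,U]$ is central and equal to $[\g,U]$, and
\begin{enumerate}
\item\label{quot} $G/\exp\fc$ is isomorphic to a quotient of $H$, and
\item\label{aff} there are a quasi-isometry $\psi\colon H\to G$, an ideal $\m$ with $[\m,[\m,\m]]\subseteq\fc$, and a homomorphism $\pi\colon H\to G/\exp\m$, such that the image of $\psi(h)$ in $G/\exp\m$ is at distance $|h|^{o(1)}$ from $\pi(h)$, as $h\to\infty$.
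\end{enumerate}
\end{thm}

\begin{cor}\label{largest}
Every simply connected, nilpotent Lie group has a largest simply connected quotient with abelian second centre, and this quotient is a quasi-isometry invariant.
\end{cor}

\begin{rems}\
\begin{enumerate}
\item P.\,Pansu \cite{Pansu83,Pansu89} proved that the graded group of the lower central series is a quasi-isometry invariant. This settles the conjecture in class at most $2$. Y.\,Shalom \cite{Shalom} proved the invariance of the Betti numbers, and R.\,Sauer \cite{Sauer} that of the real cohomology algebra (see also \cite{GK,AY}). Further examples are distinguished by their Dehn functions \cite{LPT}.
\item K.\,Das \cite{Das} has announced the full conjecture, as a consequence of the same assertion for integrable measure equivalence. That assertion conflicts with the theorem of T.\,Delabie, C.\,Llosa Isenrich and R.\,Tessera \cite{DLT} that nilpotent groups with isomorphic graded groups are integrably measure equivalent. We do not use it.
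\item We do not prove the full conjecture. The groups of class at least $3$ that remain have a nonabelian normal subgroup $T$ for which $[G,T]=[T,T]$ is central. A central product of a group of class $3$ with a Heisenberg group is an example.
\item Theorem \ref{general}(\ref{aff}) is a coarse counterpart of the theorem in \cite{MMV} that isomorphisms of Cayley graphs are affine modulo torsion. For rigidity of mappings of the asymptotic cones, see \cite{KMX} and its references.
\end{enumerate}
\end{rems}

The proof measures how far the left translations of $H$, transported to $G$, are from being left translations of $G$. The measurement is made on anisotropic boxes instead of balls (Sections \ref{prelim} and \ref{abel}). Section \ref{minimal} shows that the error is severely restricted on a box that cannot be shrunk. This is used in Section \ref{blocks} to find $U$, and in Section \ref{proof} to prove Theorem \ref{general} and its consequences.

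\section{Preliminaries}\label{prelim}

\begin{notation}
The groups $G$ and $H$ are as in Theorem \ref{general}, and $s\ge3$ is an upper bound for their nilpotence classes. They have left-invariant Riemannian metrics, and $|g|=d(e,g)$. The unit ball of $\g$ is $\BB$. The letters $c$ and $C$ denote positive constants that may change from line to line, and $R$ is a parameter that tends to infinity.
\end{notation}

\begin{defn}
A \emph{box} in $\g$ is a family of sets
\[ B_R=\Bigl\{\,\sum x_jY_j \Bigm| |x_j|\le R^{w_j}\Bigr\}, \]
where the $Y_j$ are linearly independent and the $w_j$ are real. Inclusions in boxes are always understood up to a factor $R^{o(1)}$.
\begin{itemize}
\item The \emph{$B$-weight} of a vector $Y$ is the largest $t$ with $R^tY\in B$. The $B$-weight of a linear functional $\chi$ is the smallest $t$ with $|\chi|\le R^{t+o(1)}$ on $B_R$.
\item We put $\vol B=\sum w_j$.
\item The graded vector space $\gr B$ has, in degree $t$, the vectors of weight $\ge t$ modulo those of weight $>t$.
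\item $B$ is a \emph{Lie box} if $[B,B]\subseteq B$. Then $\gr B$ is a graded Lie algebra.
\end{itemize}
\end{defn}

A box is just a filtration of a subspace, indexed by real numbers. This gives the first three of the following facts. The fourth follows by lifting to a free nilpotent group and using its dilations.
\begin{itemize}
\item Any two boxes (or a box and a subspace) have a common adapted basis. So sums, intersections and brackets of boxes are boxes. Every basis is adapted to $R^t\BB$.
\item There is a smallest box that contains a given spanning box and a given polynomially bounded family of sets.
\item A decreasing sequence of boxes $B^k\supseteq\BB$ has a limit $B$. That is, $B\subseteq B^k\subseteq R^{\delta_k}B$, with $\delta_k\to0$.
\item If the Lie box $B$ is generated by vectors $X_j$ of weights $\gamma_j>0$, then every element of $\exp B_R$ is a product of boundedly many elements $\exp tX_j$ with $|t|\le CR^{\gamma_j}$.
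\end{itemize}

Fix a quasi-isometry $\psi\colon H\to G$ that is smooth, with bounded left-invariant derivatives, and has $\psi(e)=e$ \cite{AY}. Put $\psi_a(h)=\psi(a)^{-1}\psi(ah)$. The closure of $\{\psi_a\}$ is a compact $H$-space. By choosing $\psi$ in a minimal subset, we may assume it is \emph{recurrent}: for all $b\in H$ and $r>0$, every sufficiently large ball of $H$ contains a point $a$ with $d(\psi_a(h),\psi_b(h))\le1$ for $|h|\le r$.

\begin{defn}
Let $\m$ be an ideal of $\g$, and let $M=\exp\m$. A \emph{reduction modulo $\m$} is a map $\psi'$ at bounded distance from $\psi$, with $\psi'(e)=e$ and
\[ \psi'(h)M=\pi(h)\exp u(h), \]
where
\begin{itemize}
\item $\pi\colon H\to G/M$ is a surjective homomorphism,
\item $u(H)$ spans a central subspace $\fu$ of $\g/\m$, and no nonzero linear functional on $\fu$ is bounded on $u(H)$, and
\item $\sup_a|u(ah)-u(a)|\le|h|^{o(1)}$.
\end{itemize}
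We let $\n$ be the preimage of $\fu$ in $\g$. The \emph{trivial reduction} has $\m=\g$ and $\psi'=\psi$.
\end{defn}

Fix a reduction. Multiplying $\psi'_a(h)$ on the right by a lift of $\exp(u(a)-u(ah))$ gives a map $\tilde\psi_a$ that equals $\pi$ modulo $M$ and is within $|h|^{o(1)}$ of $\psi'_a$. Choose $f_a\colon G\to H$, such that $f_a(e)=e$, $\pi(f_a(g))=gM$, and $\tilde\psi_a(f_a(g))$ is within $|g|^{o(1)}$ of $g$, uniformly in $a$. From now on, $F$ denotes any of the maps
\[ F(g)=\Phi(y)^{-1}\Phi(yg),\qquad\text{where}\quad \Phi(g)=\Phi_{a,h,b}(g)=\tilde\psi_a\bigl(h\,f_b(g)\bigr). \]
Estimates at scale $R$ are required to be uniform in $a,b\in H$, and also in $|h|,|y|\le R^N$ for each fixed $N$, with exponents that do not depend on $N$. On such balls, $F$ is a quasi-isometry with constants $R^{o(1)}$. For the trivial reduction the constants are bounded, and we require uniformity in all $h$ and $y$.

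The shift $F_x(g)=F(x)^{-1}F(xg)$ is another map of the same kind. The \emph{displacement} $\xi_F(g)=\log\bigl(g^{-1}F(g)\bigr)$ belongs to $\m$, and
\begin{equation}\label{cocycle}
\exp\xi_F(xg)=g^{-1}\exp\bigl(\xi_F(x)\bigr)\,g\cdot\exp\xi_{F_x}(g).
\end{equation}
A fixed left translation of $G$ or $H$ moves a point $g$ by $O(|g|^{1-1/s})$. Therefore
\begin{equation}\label{sublinear}
d\bigl(F(g),g\bigr)\le|g|^{1-1/s+o(1)}\quad\text{for each fixed $F$.}
\end{equation}

\begin{defn}
Fix a box that spans $\m$ and has nonnegative weights, called the \emph{floor}. The \emph{displacement box} $D=D(B)$ of a Lie box $B$ is the smallest box that contains the floor and all $\xi_F(\exp B_R)$, and satisfies $[B+D,D]\subseteq D$.
\end{defn}

\begin{lem}\label{young}
Suppose $B$ is generated by vectors $X_j$ of weights $\gamma_j>0$, and let $Q=[B+D,D]$. Then
\[ \xi_F(\exp tX_j)\in Q+R^{\gamma_j}\BB\quad\text{for }|t|\le R^{\gamma_j}, \]
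and $D$ is the smallest box that contains these vectors, $Q$, and the floor.
\end{lem}

\begin{proof}
By \eqref{cocycle}, we have $\xi_F(xg)\equiv\xi_F(x)+\xi_{F_x}(g)$ modulo $Q_r$, for $x,g\in\exp B_r$. This implies the second assertion. For the first, bisect the segment repeatedly. A functional of $Q$-weight $q$ picks up an error $2^k(2^{-k}|t|)^{q/\gamma_j}$ at the $k$th level. The total is at most $R^{\max(q,\gamma_j)+o(1)}$.
\end{proof}

We often \emph{rescale} by a Lie box $B$ with positive weights. This means that the class of $Y_j$ in $\gr B$ is identified with $R^{w_j}Y_j$. An element of $\exp(\gr B)$ has \emph{size $t$} if its component of degree $d$ is $O(t^d)$ for every $d$. A quantity is \emph{negligible}, written $\approx0$, if there exist $c,\theta>0$, such that it is at most $R^{-c}$ whenever its arguments have size $R^\theta$. The group laws of $G$ and $\exp(\gr B)$ differ negligibly. Auxiliary parameters $T$ and $1/\tau$ are always small positive powers of $R$, chosen after the negligible errors already present.

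A function $b$ on $\exp(\gr B)$ is \emph{invariant along $X$} if $b(x\exp tX)\approx b(x)$. Suppose $|b|\le R^{o(1)}$ and, for some $k$, the $k$th differences of $b$ along $X$ are negligible. Then $b$ is invariant along $X$, by polynomial interpolation on progressions of length $T$. We also need the following form of the Mautner phenomenon.

\begin{lem}\label{mautner}
Assume $|b(xg)-b(x)|\le R^{o(1)}t^c$, up to a negligible error, whenever $g$ has size $t\le1$. If $b$ is invariant along $X$, then it is invariant along the ideal generated by $X$.
\end{lem}

\begin{proof}
Work modulo the largest ideal along which $b$ is invariant. Suppose $b$ is invariant along some $X\ne0$, and choose $X$ in the lowest possible term of the upper central series. It is not central, so there exist $Y$ and $j\ge1$ with $Z=(\ad X)^jY\ne0$ and $[X,Z]=0$. Conjugating $\exp(j!\,T^{-j}tY)$ by $\exp TX$ gives $\exp(tZ+O(1/T))$. So $b$ is invariant along $Z$. This contradicts the choice of $X$.
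\end{proof}

\section{Displacement in the abelianization}\label{abel}

For a character $\lambda$ of $\g$ and $Y\in\g$, write $\lambda\perp Y$ if, for the trivial reduction,
\[ \lambda\bigl(\xi_F(\exp tY)\bigr)=O(t^{1-c})\quad\text{uniformly in $F$, for some $c>0$.} \]
The same bound then holds for every reduction, up to $R^{o(1)}$. The relation is linear in $\lambda$. It is also linear in $Y$, because $\exp t(Y+Y')$ is within $t^{1-c}$ of $\bigl(\exp(\sqrt t\,Y)\exp(\sqrt t\,Y')\bigr)^{\lfloor\sqrt t\rfloor}$. It holds whenever $Y\in[\g,\g]$.

Call a subspace $E$ of $\g/[\g,\g]$ \emph{stable} if $\lambda\perp E$ for every $\lambda$ that vanishes on $E$. Fix a maximal chain $0=E_0\subset E_1\subset\cdots$ of stable subspaces, and a basis adapted to it. Let $\Lambda_i$ be the span of the dual vectors that belong to $E_i/E_{i-1}$.

\begin{defn}
The index $i$ is a \emph{block} if $\Lambda_i\not\perp E_i$. Let $\g_0$ be the common kernel of the $\Lambda_i$, over all blocks. A \emph{lift} is a subspace $U=\bigoplus U_i$ of $\g$, indexed by the blocks, such that $U_i$ projects into $E_i$, is dual to $\Lambda_i$, and is killed by $\Lambda_j$ for the other blocks $j$. We let $\fj$ be the ideal generated by $U$.
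\end{defn}

If $i$ is a block, then
\begin{equation}\label{critical}
\text{no nonzero $\lambda\in\Lambda_i$ satisfies $\lambda\perp U_i$.}
\end{equation}
Otherwise, $E_i\cap\ker\lambda$ would be stable, hence equal to $E_{i-1}$, and then $\Lambda_i\perp E_i$.

Give the basis vectors that belong to $E_i/E_{i-1}$ a weight $\rho_i$, where $\rho_1>\rho_2>\cdots\ge1$ are very close to $1$. Let $B^0$ be the Lie box generated by preimages of these vectors in $\g$.

\begin{lem}\label{gap}
There exists $\kappa>0$, such that if $U$ is a lift and $X$ has $B^0$-weight $\rho$, then $\xi_F(\exp tX)=O(t^{1-\kappa})$ modulo the subspace
\[ L=\{\,Y\mid Y\text{ has $B^0$-weight}>\rho\,\}+\sum_{\rho_i\ge\rho}U_i+[\g,\fj]. \]
\end{lem}

\begin{proof}
Apply Lemma \ref{young} to $B^0$, with floor $\BB\cap\m$. Modulo $Q\subseteq[\g,\g]$, the displacement along a generator of weight $\rho_i$ has norm at most $R^{\rho_i}$. Its image modulo $E_i$ (or modulo $E_{i-1}$, if $i$ is not a block) has norm at most $R^{1-c}$. So it belongs to $Q+R^{-c}B^0+U$, where $U_i$ has weight $\rho_i$. By induction along the lower central series, $D(B^0)\subseteq R^{-c}B^0+U+[\g,\fj]$. Now take $R=t^{1/\rho}$.
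\end{proof}

\begin{notation}
Fix $K=s+2$, a number $K^+$ slightly larger than $K$, and $\eta\in(0,1/2)$. Let $\Gamma$ be a box with the same flag of subspaces as $B^0$, but with weights in $[K,K^+]$, in the same order. Choose its distinct weights to be linearly independent over $\mathbb Q$, and let $\eps_0>0$ be smaller than their differences. We take $K^+-K$ and $\eps_0$ so small that
\[ K^+<K+\tfrac12,\qquad \eps_0<\tfrac12,\qquad \max(1-\kappa,\,1-1/s)\,K^+<K-\eps_0. \]
Every lift $U$ is now regarded as a box, in which $U_i$ has its $\Gamma$-weight $k_i$. We use two floors. In Section \ref{blocks}, the reduction is trivial and the floor is $R^\eta\BB$. In Section \ref{proof}, a lift $U\subseteq\m$ is fixed and the floor is $R^\eta(\BB\cap\m)+U$.
\end{notation}

\begin{lem}\label{closure}
If the Lie box $B\supseteq R\BB$ is generated by $B\cap\Gamma$, then
\[ D\subseteq[B+D,D]+R^{-\eps_0}\Gamma+U+R^{K^+}\bigl(\BB\cap[\g,\fj]\bigr). \]
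\end{lem}

\begin{proof}
Let $X$ be a basis vector of $B\cap\Gamma$, of weight $\gamma$, and let $|t|\le R^\gamma$. Compare Lemmas \ref{young} and \ref{gap} in a basis that is adapted to both $Q$ and $L$. This gives
\[ \xi_F(\exp tX)\in Q+R^\gamma(\BB\cap L)+R^{(1-\kappa)\gamma}\BB. \]
Since $\gamma$ is at most the $\Gamma$-weight of $X$, this lies in the stated box. So does the floor.
\end{proof}

\section{Minimal boxes}\label{minimal}

Fix finitely many \emph{pairs} $(A,W)\in\g\times\g$ (possibly none). Let $B^{\max}$ be the Lie box generated by $\Gamma$.

\begin{defn}
A Lie box $B$ is \emph{admissible} if
\begin{itemize}
\item it is generated by $B\cap\Gamma$,
\item it contains $R\BB$, a lift $U$, and $R^{K/2}A$ and $R^KW$ for every pair, and
\item $D(B)\subseteq R^{-\eps}B+J$, where $J=U+[B,U]+[B,[B,U]]+\cdots$ and
\[ \eps=\eps(B)=\eps_0\exp\bigl(2\vol B-2\vol B^{\max}\bigr). \]
\end{itemize}
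\end{defn}

In particular, $D\subseteq B$. Every vector of $[\g,\fj]$ has $J$-weight at least $K+1$, so
\begin{equation}\label{low}
D\cap R^{K^+}\BB\subseteq R^{-\eps}B+U\qquad\text{and}\qquad D\cap R^{K^+}\BB\cap\g_0\subseteq R^{-\eps}B.
\end{equation}
The box $D$ contains a lift, by \eqref{critical} for the first floor and by definition for the second. By \eqref{low}, such a lift agrees with $U$ modulo $R^{-\eps}B$, so it can replace $U$ in the definition. We therefore always assume $U\subseteq D$. Then $J\subseteq D$.

\begin{lem}
There is an admissible box that contains no other admissible box.
\end{lem}

\begin{proof}
Lemma \ref{closure} and induction along the lower central series show that $B^{\max}$ is admissible. Choose a decreasing sequence of admissible boxes $B^k$, such that $\vol B^{k+1}$ is within $1/k$ of the infimum over the admissible boxes in $B^k$. The limit $B$ satisfies the first two conditions. A lift in $D(B)$ lies in every $D(B^k)$, so it can be used for every $B^k$. Hence the third condition passes to the limit. The choice of the volumes makes $B$ minimal.
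\end{proof}

Let $B$ be admissible, and put $\bg=\gr B$ and $\bd=\gr D$. Then $\bd$ is a graded Lie algebra and a graded $\bg$-module. Let $\bar A,\bar W\in\bg$ be the classes of $A$ and $W$ in degrees $K/2$ and $K$. (They may be zero.) For the rest of this section, assume $\nu$ is a nonzero linear functional on $\bd$, homogeneous of degree $a$, such that
\begin{equation}\label{nu}
a>K^+,\qquad \nu([\bd,\bd])=0,\qquad \nu\circ(\bar A^2-\bar W)=0\ \text{ for every pair.}
\end{equation}
Let $\bd_1$ be the largest submodule in $\ker\nu$, and let $V=\bd/\bd_1$. Let $\bk$ be the ideal of $\bg$ generated by
\begin{itemize}
\item the homogeneous elements of degree at most $K^+$ that act trivially on $V$,
\item the elements of degree $1$, and
\item all $\bar A$ and $\bar W$.
\end{itemize}
Rescale the arguments by $B$ and the values by $D$, and let $\beta_x(g)$ be the image of $\xi_{F_x}(g)$ in $V$. Since $[\bd,\bd]\subseteq\bd_1$, \eqref{cocycle} becomes linear:
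\begin{equation}\label{linear}
\beta_x(gg')\approx g'^{-1}\beta_x(g)+\beta_{xg}(g').
\end{equation}
The definition of $D$, at scale $tR$, shows that, up to a negligible error,
\begin{equation}\label{holder}
\text{if $g$ has size $t$, then the part of $\beta_x(g)$ of degree $d$ is at most $R^{o(1)}t^d$.}
\end{equation}

\begin{prop}\label{key}
We have $\beta_x(g)\approx0$ for $g\in\exp\bk$.
\end{prop}

The proof has three steps.

\begin{Step}\label{liouville}
Suppose $\zeta\colon\exp\bg\to V$ is bounded by $R^{o(1)}$, and $\zeta(xg)-g^{-1}\zeta(x)$ satisfies the bound in \eqref{holder}. Then $\zeta$ is invariant along $\bk$.
\end{Step}

\begin{proof}
We first consider $b=\nu\circ\zeta$. By Lemma \ref{mautner}, it suffices to treat the generators of $\bk$.

Suppose $X$ has degree $k\le K^+$ and acts trivially. A step $\exp\tau X$ changes $b$ by at most $R^{o(1)}\tau^{a/k}$. Since $a>k$, the sum of $1/\tau$ such changes is negligible.

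Suppose $X$ has degree $1$. Since $X^sV=0$, the $s$th difference of $b$ with step $\exp\tau X$ is at most $R^{o(1)}\tau^a$. The $s$th difference with step $\exp X$ is a sum of $\tau^{-s}$ of these, and $a>s$. Since $b$ is bounded, it is invariant along $X$.

For a pair, we use an entropy argument (cf.\ \cite{BDKY}). Let $w=\exp(\tau^2\bar W/2)$, and let $\mu$ be the uniform measure on the two elements $g_\pm=w\exp(\pm\tau\bar A)$. The average of $g_\pm^{-1}$ on $V$ is $1+\frac12\tau^2(\bar A^2-\bar W)+O(\tau^4)$. By \eqref{nu}, and because $2a/K>2$, the function $b$ is $\mu$-harmonic up to an error $\tau^{2+c}$. Taking $T$ to be a small power of $1/\tau$, we obtain
\[ b(x)\approx\int b(xg)\,d\mu^{*n}(g)\qquad\text{for }n\le2T/\tau^2. \]
The entropy of $\mu^{*n}$ is $O(\log n)$, because the group generated by $g_\pm$ has polynomial growth. So its increment from $n$ to $n+1$ is $O(n^{-1}\log n)$ for some $n$ between $T/\tau^2$ and $2T/\tau^2$. This increment is the average relative entropy of the measures $g_\pm\mu^{*n}$ with respect to $\mu^{*(n+1)}$. By Pinsker's inequality, left translation by $g_-^{-1}g_+=\exp2\tau\bar A$ moves $\mu^{*n}$ by $O(\sqrt{n^{-1}\log n})$ in total variation. Translation by $\exp t\bar A$, with $t\le1$ a multiple of $2\tau$, therefore moves it by $O(\sqrt{T^{-1}\log n})$. So $b$ is invariant along $\bar A$, and hence along the ideal that it generates. Now the displayed formula says that $b(x)\approx b(xw^n)$, so $b$ is invariant along $\bar W$.

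The dual of $V$ is spanned by the functionals $\nu\circ Y_1\cdots Y_l$, with $Y_j\in\bg$ homogeneous. Suppose $v\circ\zeta$ is invariant along $\bk$, where $v$ has degree $d$. If $Y$ has degree $k$ and $v\circ Y\ne0$, then $d>k$, because all degrees in $V$ are positive. So
\[ v\bigl(Y\zeta(x)\bigr)\approx\tau^{-1}\bigl(v\zeta(x)-v\zeta(x\exp\tau Y)\bigr). \]
The right side is invariant along the ideal $\bk$. Induction on $l$ completes the proof.
\end{proof}

We now use induction along a central series of $\bg$. Assume Proposition \ref{key} holds for a graded ideal $\bk_1\subset\bk$. Let $Z\in\bk$ be homogeneous, of degree $k$, with $[\bg,Z]\subseteq\bk_1$, and put $z=\exp Z$.

\begin{Step}\label{const}
We have $\beta_{xz}(z)\approx\beta_x(z)$.
\end{Step}

\begin{proof}
For $n\in\exp\bk_1$, \eqref{linear} gives $n^{-1}\beta_x(g)\approx\beta_{xgng^{-1}}(g)$. For $g$ of size $1$, the left side is a polynomial in $n$ and the right side is bounded by $R^{o(1)}$. So $\exp\bk_1$ acts negligibly on these values of $\beta$ and, by \eqref{linear}, on all of them. Therefore each of the functions $x\mapsto\beta_e(xz^j)$ satisfies the second hypothesis of Step \ref{liouville}.

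Let $\zeta(x)$ be the $s$th difference of the sequence $\beta_e(xz^j)$. Since $(z^{-1}-1)^s=0$ on $V$, \eqref{linear} shows that $\zeta$ is bounded by $R^{o(1)}$. So $\zeta$ is invariant along $Z$. This means that $\beta_e(xz^j)$ is a polynomial in $j$, up to a negligible error. The same is then true of $\beta_{xz^j}(z)$. This sequence is bounded, so it is nearly constant.
\end{proof}

\begin{Step}
Completion of the proof of Proposition \ref{key}.
\end{Step}

\begin{proof}
It suffices to show $\beta_x(z)\approx0$, since shorter segments correspond to smaller values of $R$. Assume this holds in degrees less than $d$, and let $v$ be a functional of degree $d$ on $V$. Represent $v$ by a functional on $\m$, and $Z$ by a vector in $\g$. Put $\alpha=d/k$ and $\varphi(t)=v\bigl(\xi_F(\exp tZ)\bigr)$. By Step \ref{const},
\[ |\varphi(t)|\le t^{\alpha+o(1)}\qquad\text{and}\qquad|\varphi(2t)-2\varphi(t)|\le t^{\alpha-c}. \]
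If $\alpha>1$, summing over smaller dyadic scales gives $|\varphi(t)|\le t^{\alpha-c}$, as desired. If $\alpha<1$, we sum over larger scales instead. If $\alpha=1$, then $\varphi(t)=\sigma t+O(t^{1-c})$, and we must show $\sigma=0$.

We claim that, for each fixed $F$,
\begin{equation}\label{fixedF}
\xi_F(\exp B_R)\subseteq R^{-c}B_R.
\end{equation}
Rescale the values by $B$, using a basis of vectors in $U$ and in $\g_0$. The coordinates along $U$ are negligible by \eqref{sublinear}. The other coordinates of degree at most $K^+$ are negligible by admissibility. Consider a coordinate of degree $d'>K^+$, and assume those of lower degree are negligible. By \eqref{cocycle}, a step $\exp\tau X$ along a generator of $\bg$ changes it by at most $R^{o(1)}\tau^{d'/K^+}$. Summing these changes proves the claim.

A fixed shift of $F$ does not change $\sigma$, by \eqref{linear} and \eqref{holder}. So we may write $\sigma=\sigma(a,h,b)$, for $a,h,b\in H$. The maps $\Phi_{a,h,b}\circ\Phi_{b,h',b'}$ and $\Phi_{a,hh',b'}$ differ by subpolynomial elements of $M$, which are negligible because $\eta>0$. Also, \eqref{fixedF} shows that displacements add, up to $R^{-c}D$, when two fixed maps are composed. Hence
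\[ \sigma(a,hh',b')=\sigma(a,h,b)+\sigma(b,h',b'). \]
The uniformity of our estimates gives $|\sigma(a,h,b)|\le|h|^{o(1)}$, uniformly in $a$ and $b$. So the homomorphism $h\mapsto\sigma(a,h,a)$ is zero. Thus $\sigma(a,h,b)=\sigma_0(a)-\sigma_0(b)$, where $\sigma_0(a)=\sigma(a,a^{-1},e)$ is bounded.

By the definition of $\tilde\psi_a$, the map $F$ that belongs to $\Phi_{a,a^{-1},e}$ is conjugation by an element $\exp Y$, up to subpolynomial errors in $M$. Here $Y\in\n$ is a preimage of $u(a)$. The displacement of this conjugation is a polynomial, and its linear term shows that $[B,Y]\subseteq D$. Since $u(H)$ spans $\fu$, we obtain
\begin{equation}\label{inner}
[B,\BB\cap\n]\subseteq D.
\end{equation}
It also shows that $\sigma_0(a)=v([Z,Y])$. (Terms with two factors $Y$ are negligible, and terms with two factors $Z$ have degree greater than $d$.) The right side vanishes for $Y\in\m$, because $\eta>0$. So $\sigma_0$ is a linear function of $u(a)$. Being bounded, it is zero.
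\end{proof}

Note that the proof of \eqref{inner} does not depend on $\nu$.

\begin{prop}\label{shrink}
Assume $B$ is minimal and the image of $U$ in $\bd$ lies in $\bd_1$. Then $\bk=\bg$, and $V$ is generated by its elements of degree $\eta$.
\end{prop}

\begin{proof}
The image of $J$ lies in $\bd_1$, so $U$ acts trivially on $V$ and its image in $\bg$ lies in $\bk$. Suppose $\bk\ne\bg$. Choose a basis $\{X_j\}$ of $B$, made of vectors in $U$ and in $\g_0$, part of which represents a basis of $\bk$. Multiply the weights of the other basis vectors by $1-\delta$, where $\delta>0$ is a small constant. Since $\bk$ is an ideal, the result is a Lie box $B'$. It contains $R\BB$, $U$, $R^{K/2}A$ and $R^KW$.

Let $B''$ be the Lie box generated by $B'\cap\Gamma$, and put $D''=D(B'')$ and $\eps'=(1-\delta)\eps$. Since $\vol B''\le\vol B-\delta$, we have $\eps(B'')\le\eps'$. We contradict minimality by showing that $B''$ is admissible.

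Let $\mathfrak i$ be the ideal spanned by $U$ and the vectors of $B$-weight greater than $K^+$. We claim that
\begin{equation}\label{newD}
D''\subseteq R^{-\eps'}B'+\mathfrak i.
\end{equation}
The right side contains the floor, and is closed under brackets with itself and with $B'$. So it suffices to consider the displacement along each $X_j$. If the weight of $X_j$ was reduced, this displacement is in $D_{R^{1-\delta}}$, which lies in the right side by the admissibility of $B$.

Otherwise, Proposition \ref{key} shows that the displacement is in $D_1+R^{-c}D$, where $D_1\subseteq D$ is a box that represents $\bd_1$. The second summand causes no difficulty when $\delta$ is small. Let $R^dY$ be a basis element of $D_1$. Write $Y=Y'+Y''$, with $R^dY'\in J$ and $R^{d+\eps}Y''\in B$. There is nothing to prove unless the $B$-weight of $Y''$ is exactly $d+\eps$, and is at most $K^+$. In that case, for $\xi=j+R^{-\eps}X\in D$, with $j\in J$ and $X\in B$, we have
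\[ [R^{d+\eps}Y'',\xi]=[R^{d+\eps}Y'',j]+[R^dY,X]-[R^dY',X]\in J+[D_1,B]. \]
So $Y''$ acts trivially on $V$. Its class is therefore in $\bk$, and $R^{d+\eps}Y''\in B'$. This proves \eqref{newD}.

Let $J''$ be the analogue of $J$ for $B''$. By Lemma \ref{closure} and \eqref{newD},
\[ D''\subseteq[B''+D'',D'']+J''+\bigl(R^{-\eps_0}\Gamma\cap(R^{-\eps'}B'+\mathfrak i)\bigr). \]
Looking at coordinates in the basis $\{X_j\}$, we see that the last summand lies in $R^{-\eps'}(B'\cap\Gamma)$. Induction along the lower central series now gives $D''\subseteq R^{-\eps'}B''+J''$. So $B''$ is admissible.

Hence $\bk=\bg$, so every displacement is negligible in $V$. By the minimality in the definition of $D$, the module $V$ is generated by the image of the floor. Since $U$ maps to zero, this image has degree $\eta$.
\end{proof}

\section{The blocks lie in the second centre}\label{blocks}
\setcounter{Step}{0}

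This section proves the following result.

\begin{prop}\label{central}
There is a lift $U$, such that $[U,U]$ is central and equal to $[\g,U]$.
\end{prop}

Take the trivial reduction, no pairs, and a minimal admissible box $B$. Write $F_{a,b}=\psi_a\circ f_b$. Up to bounded errors, every $F$ is one of these maps, composed with left translation by a bounded element. The difference is negligible in what follows.

\begin{Step}
We have $\bd=\bj\oplus\bd_0$, where $\bj$ is the subalgebra generated by $U$, and $\bd_0$ is central, has degrees at most $K^+$, and is represented by elements of $R^{-\eps}B$.
\end{Step}

\begin{proof}
Suppose some $\nu$ satisfies \eqref{nu}. Since $U\subseteq D$, it acts trivially on $V$. By Proposition \ref{key}, the displacement along $U_i$ is negligible in $V$. By \eqref{critical}, we may therefore replace $U$ with a lift in $D$ whose image lies in $\bd_1$. Now Proposition \ref{shrink} shows that the action of $\bg$ on $V$ is generated by elements of degree $1$, and that $V$ is generated in degree $\eta$. So $a\le\eta+s<K$, a contradiction.

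Thus $[\bd,\bd]$ contains everything of degree greater than $K^+$. We have $D=J+(D\cap R^{-\eps}B)$, and the second summand is central in $\bd$. It follows that the image of $J$ is generated by $U$, and contains $[\bd,\bd]$. By \eqref{low}, we may take $\bd_0$ to be the part of $\gr(D\cap\g_0)$ in degrees at most $K^+$.
\end{proof}

Since the $k_i$ are independent over $\mathbb Q$, the algebra $\bj$ is graded by the number of letters from each block. Let $S_i$ be the Carnot subgroup of $\exp\bj$ that is generated by $U_i$.

Rescale both arguments and values by $D$. Then $F$ becomes a map of $\exp\bd$, and $F_x$ takes elements of size $t$ to elements of size $R^{o(1)}t$. For $g\in\exp\bd_0$, we have $g\in\exp B_{R^{1-c}}$, so $F_x(g)\approx g$. Hence, up to negligible errors, $F$ induces a map $\bar F$ of $\exp\bj$, and this is compatible with composition. In particular, $\bar F_{b,a}$ is an inverse of $\bar F_{a,b}$.

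Furthermore, $\bar F_x$ preserves $S_i$, up to negligible errors. Indeed, let $X\in U_i$, and consider the coordinates of $\bar F_x(\exp X)$ that involve another block. Those in $U_j$ are negligible, by the Lipschitz bound if $k_j>k_i$, and by the stability of $E_i$ if $k_j<k_i$. The others have degree greater than $k_i$, so they are negligible by subdivision and induction, as in the proof of \eqref{fixedF}.

\begin{Step}\label{cross}
Distinct blocks commute in $\bj$.
\end{Step}

\begin{proof}
Suppose not. Then $\bj$ has a quotient $U_i\oplus U_j\oplus\RR$ whose bracket is a nonzero pairing $\langle\,,\rangle$ of $U_i$ with $U_j$. Let $u_i$ and $u_j$ be the components of $\bar F$ in $U_i$ and $U_j$. By Lemma \ref{mautner}, each is invariant along the ideal generated by the other block.

Let $x=\exp X$ with $X\in U_i$, and let $g\in S_j$. Put $w_1=xgx^{-1}g^{-1}$ and $w_{l+1}=xw_lx^{-1}w_l^{-1}$. Then $w_s=e$, and $w_s$ is a product of the words $x^lw_1^{\pm1}x^{-l}$. Follow $\bar F$ around this loop. Each of these words changes the central coordinate by $\pm\langle u_i(x^{l+1})-u_i(x^l),u_j(g)\rangle$. Adding them gives
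\[ \langle\Delta^su_i,\,u_j(g)\rangle\approx0, \]
where $\Delta^s$ is the $s$th difference along the powers of $x$. Since $\bar F$ is invertible on $S_j$, we can prescribe $u_j(g)$.

So there is a nonzero $\lambda\in\Lambda_i$, such that $\varphi(t)=\lambda(\xi_F(\exp tX))$ satisfies $\Delta_t^s\varphi=O(t^{1-c})$, uniformly in $F$. We have $\Delta_{2t}^l=(2+\Delta_t)^l\Delta_t^l$, and $\varphi(t)=o(t)$ by \eqref{sublinear}. Summing over larger dyadic scales gives $\Delta_t^l\varphi=O(t^{1-c})$ for $l=s-1,\dots,1$ in turn. So $\lambda\perp U_i$, contrary to \eqref{critical}.
\end{proof}

It remains to show that $S=S_i$ has class at most $2$. Suppose it does not. The linear functionals on its third layer give a nonzero space $\mathcal T$ of trilinear forms on $U_i$.

Let $\bff$ be the free nilpotent Lie algebra of class $s$ on $U_i$. The Carnot group $\exp\bff$ has dilations $\delta_r$, balls $\cB(x,r)$, and homogeneous dimension $q$. Let $u=u_F\colon\exp\bff\to U_i$ be the composite of the natural homomorphism to $G$, the map $F$, and the projection defined by $\Lambda_i$. These functions are uniformly coarsely Lipschitz. At scale $r=R^{k_i}$, the function $u$ is the first-layer component of $\bar F$.

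\begin{Step}\label{kempf}
The Pl\"ucker vector of $\mathcal T$ is semistable for $\mathrm{SL}(U_i\otimes\CC)$.
\end{Step}

\begin{proof}
Suppose it is unstable. We use the following facts from invariant theory. An unstable real vector has an optimal destabilizing one-parameter subgroup defined over $\RR$, whose parabolic subgroup contains the stabilizer of the line through the vector \cite{Kempf}. The limit of this line under the one-parameter subgroup has the same optimal parabolic subgroup \cite[Prop.~1.9]{RR}.

So $U_i$ has a basis $X_j$ and weights $p_j$, not all equal, with the following property. Write $\mathcal T$ in the basis $\ell^{p_j}X_j$, where $1\le\ell\le\infty$ and $\ell=\infty$ denotes the limit. Then every invertible linear map that preserves the resulting space also preserves each subspace $\operatorname{span}\{X_j\mid p_j\ge p\}$.

Put $r_j=r\max(1,r/r_*)^{\gamma p_j}$. We claim that there are constants $C$, $r_*$ and $\gamma>0$, such that, for all $F$ and all $r\ge1$,
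\[ \text{the $l$th coordinate of $u_F(\exp tX_j)$ is at most $Cr_l$, for $|t|\le r_j$.} \]
Fix $C$ so that this follows from the Lipschitz bound when $p_l\ge p_j$ or $r\le r_*$. If the claim is false, take $\gamma\to0$ and $r_*\to\infty$, and choose a counterexample with $r$ within a factor $2$ of the least possible.

Rescale $S$ by the Lie box generated by the vectors $r_jX_j$. A subsequence of the rescaled groups converges to a Carnot group $S_\infty$, whose trilinear forms are one of the spaces described above. This rescaling differs from a dilation by factors $r^{O(\gamma)}$, so negligible errors still tend to $0$. By the choice of $r$, a rescaled horizontal step of length $t\le1$ changes $u$ by $O(t^{1-O(\gamma)})$. Bisecting down to steps of length $r^{-\theta}$, as in Lemma \ref{young}, shows that it changes the $d$th layer of $\bar F$ by $O(t^{d-O(\gamma)})+o(1)$. So a subsequence of the maps $\bar F$ converges to a Lipschitz map of $S_\infty$, and the same is true of their inverses.

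By Pansu's theorem \cite{Pansu89}, the limit has a derivative almost everywhere, and this derivative is a graded automorphism. It therefore preserves the flag. So the $l$th coordinate of the limit is constant along $X_j$ when $p_l<p_j$. This contradicts the choice of the counterexamples, and proves the claim.

The claim implies that $E_{i-1}$ and the $X_j$ of largest weight span a stable subspace. This contradicts the maximality of the chain.
\end{proof}

The next step is a form of the rank-one criterion for rigidity of Carnot groups (cf.\ \cite{OW}). Consider the linear system
\begin{equation}\label{contact}
X\xi_2+[X,\xi_1]=0,\qquad X\xi_3+[X,\xi_2]=0\qquad(X\in U_i),
\end{equation}
where $\xi_j$ is a function from $\exp\bff$ to the $j$th layer of $S$.

\begin{Step}\label{finite}
Every left-invariant derivative of $\xi_1$ of sufficiently high degree is a linear combination of derivatives of the left sides of \eqref{contact}.
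\end{Step}

\begin{proof}
The system defines a finitely generated, graded module $\mathcal M$ over the enveloping algebra of $\bff$. We wish to show that $\dim\mathcal M<\infty$.

If $\mathcal M/[\bff,\bff]\mathcal M$ is infinite-dimensional, the Nullstellensatz provides a nonzero complex character $\lambda$ and a nonzero complex solution of $\lambda(X)\xi_{j+1}+[X,\xi_j]=0$, for $j=1,2$. Then $\xi_1\ne0$ and $[X',[X,\xi_1]]=\lambda(X)\lambda(X')\xi_3$. If $\xi_3=0$, the forms in $\mathcal T$ vanish whenever one argument is $\xi_1$, so $\mathcal T$ is unstable. If $\xi_3\ne0$, then $\lambda(\xi_1)=0$. Give $\xi_1$ weight $3$, a complement to it in $\ker\lambda$ weight $0$, and a vector outside $\ker\lambda$ weight $-2$. The sum of the weights is positive, but every monomial of every form in $\mathcal T$ has weight at most $0$. So $\mathcal T$ is again unstable. By Step \ref{kempf}, we conclude that $\mathcal M/[\bff,\bff]\mathcal M$ is finite-dimensional.

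Now use induction on the dimension of the graded Lie algebra that acts. If $Z$ is a nonzero, homogeneous, central element of its derived algebra, we may assume $\mathcal M/Z\mathcal M$ is finite-dimensional. Then $\mathcal M$ is finitely generated over $\RR[Z]$. On the finite-dimensional module $\mathcal M/(Z-1)\mathcal M$, the element $Z$ acts as the identity and has trace $0$. So this module is zero. The graded $\RR[Z]$-module $\mathcal M$ is therefore a torsion module, hence finite-dimensional.
\end{proof}

Let $\cK$ be the set of linear maps of $U_i$ that, viewed as functions on $\exp\bff$, are locally uniform limits of functions $r^{-1}u_F\circ\delta_r$ with $r\to\infty$. (Such sets of linear blow-downs, and their extreme points, are studied in \cite{MST}.) As in Step \ref{kempf}, every limit of these functions, linear or not, is the first layer of a bi-Lipschitz map of $S$. Its derivative is in $\cK$ almost everywhere. Thus $\cK$ is a compact set of invertible maps, and it contains the identity by \eqref{sublinear}.

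Fix an inner product on the target $U_i$ and a basis $X_j$. Put $|A|^2=\sum|AX_j|^2$, and let $A_0\in\cK$ have maximal norm. For suitably large integers $N$ and $k$, we use the following quantities:
\begin{itemize}
\item $A_h(x)$ is the linear map with $A_h(x)X_j=\bigl(u(x\exp hX_j)-u(x)\bigr)/h$.
\item $\sigma(x,r)^2$ is the supremum, over $h_0\le h\le r$, of the mean of $|A_h-A_0|^2$ on $\cB(x,r)$.
\item $\bar A(x,r)$ is the average of the distributional horizontal derivative of $u$ against a fixed smooth probability density, translated and dilated to be positive on $\cB(x,2r)$.
\item $\ex(x,r)$ is $r^{-1}$ times the root-mean-square distance on $\cB(x,r)$ from $u$ to the affine functions of the first layer.
\item $p(x,r)$ is the supremum of $r^{-1}\left|\int u(x\,\delta_rg)\,\phi(g)\,dg\right|$, over all $\phi$ that are supported in $\cB(e,1)$, have $C^k$-norm at most $1$, and annihilate the polynomials of degree at most $N$.
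\end{itemize}
The next step is an $\eps$-regularity argument in the spirit of \cite{Evans}. The maximality of $A_0$ takes the place of a Caccioppoli inequality.

\begin{Step}\label{epsreg}
For every small $\delta>0$, there exist $\delta_0,h_0,r_0,b>0$ with the following property. Suppose $|u-A_0|\le\delta_0r_1$ on $\cB(e,r_1/\delta_0)$. Then, for $r_0\le r\le r_1$,
\[ \sigma(e,r)^2\le\delta\qquad\text{and}\qquad p(e,r)+\ex(e,r)\le(r_0/r)^b+(r/r_1)^b. \]
\end{Step}

\begin{proof}
We need three kinds of estimates.

First, the derivative of every limit function has norm at most $|A_0|$. By Jensen's inequality and compactness, a smooth average of $|A_h|^2$ over a ball much larger than $h$ is at most $|A_0|^2+o(1)$, where $o(1)\to0$ as $h_0\to\infty$. Expand $|A_h-A_0|^2$, and note that long difference quotients are averages of short ones. This gives
\begin{equation}\label{cacc}
\sigma(x,r)^2\lesssim|\bar A(x,r)-A_0|+o(1).
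\end{equation}

Second, Poincar\'e's inequality gives $\ex(x,r)\lesssim\sigma(x,Cr)+r^{-c}$. We claim that, when $\sigma(x,Cr)$ is small,
\begin{equation}\label{quad}
p(x,r)\lesssim\ex(x,Cr)\,\sigma(x,Cr)+r^{-c}.
\end{equation}
Rescale so that $r=1$. The best affine approximation to $u$ has a slope $A$ that is within $O(\sigma)$ of $A_0$, so is invertible. Let $\pi_A\colon\exp\bff\to S$ be the corresponding homomorphism, and put $\xi=\log(\pi_A^{-1}\bar F)$. After a left translation of $\bar F$, we may assume that $\xi_1$ is the error of the affine approximation and that $\xi_2$ has mean zero. Take difference quotients along $X=X_j$ with step $h=r^{1-\theta}$, and put $Y=(A_h-A)X$. Up to errors $r^{-c}$, the Campbell--Hausdorff formula gives
\[ X\xi_2+[AX,\xi_1]=\tfrac12[\xi_1,Y],\qquad X\xi_3+[AX,\xi_2]=\tfrac12[\xi_2,Y]+\tfrac1{12}[\xi_1,[\xi_1,Y]]. \]
Both $\xi_1$ and $Y$ are bounded. The first equation and Poincar\'e's inequality give $\|\xi_2\|_2\lesssim\|\xi_1\|_2+r^{-c}$ on a smaller ball. So the right sides have $L^1$-norm $O(\ex\cdot\sigma+r^{-c})$. The automorphism of $\bff$ induced by $A$ changes the left sides into those of \eqref{contact}. A test function with enough vanishing moments is a sum of left-invariant derivatives of high degree of test functions. So Step \ref{finite} and integration by parts prove \eqref{quad}.

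Third, on $\cB(x,t)$, the function $u$ is weakly within $O(t\,p(x,t))$ of a polynomial of degree at most $N$. Compare these polynomials at consecutive dyadic scales $t\ge r$. For $t<r$, decompose $u$ by convolution with a kernel that reproduces such polynomials. Writing $\bar p(t)$ for the root mean square of $p(\cdot,t)$ on $\cB(x,r)$, we obtain
\begin{align}
|\bar A(x,r)-A_0|&\lesssim\delta_0+\sum_{r\le t\le r_1}p(x,t),\label{drift}\\
\ex(x,r)&\lesssim\delta_0\frac r{r_1}+\frac1r+\sum_{r\le t\le r_1}\frac rt\,p(x,t)+\sum_{1\le t\le r}\frac tr\,\bar p(t).\label{excess}
\end{align}

Now put $\rho(x)=\rho_0+|x|^2/r_1$, and consider the region $\rho(x)\le r\le r_1$. Assume $\sigma^2\le\delta$ on this region. By \eqref{cacc}, this is true when $\rho_0=r_1/2$. (At scales comparable to $r_1$, all of our quantities are as small as we wish.) For a small constant $b>0$, let
\[ m(x,r)=(\rho(x)/r)^b+(r/r_1)^b, \]
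and let $P$ be the supremum of $p/m$ on the region.

Fix $(x,r)$ in the region, and let $\rho^*$ be the maximum of $\rho$ on $\cB(x,r)$. Then $\rho^*/r\lesssim\rho(x)/r+r/r_1$. The scales $t\ge\rho^*$ contribute $O(Pm)$ to \eqref{excess}. For $t<\rho^*$, we have two bounds, up to terms that are harmless when $\rho_0$ is large:
\begin{itemize}
\item $\bar p(t)\lesssim\delta^{1/2}$, by Poincar\'e's inequality, and
\item $\bar p(t)\lesssim(\rho^*/t)^q\delta$, because $p\lesssim\sigma^2$ by \eqref{quad}, and $\sigma(y,t)^2\le(\rho^*/t)^q\sigma(y,\rho^*)^2$.
\end{itemize}
Using the smaller of these at each scale, we see that the scales $t<\rho^*$ contribute $O(\delta^{1/2+c}\rho^*/r)$. So $\ex\lesssim(P+\delta^{1/2+c})\,m$, provided that $\delta_0$ is small and $\rho_0\ge r_0$ is large. Then \eqref{quad} gives $P\lesssim\delta^{1/2}P+\delta^{1+c}$, so $P\lesssim\delta^{1+c}$.

By \eqref{drift} and \eqref{cacc}, it follows that $\sigma^2\lesssim\delta^{1+c}$ on the region. Halving the radius multiplies $\sigma^2$ by at most $2^q$. So our assumption remains true when $\rho_0$ is halved. We continue until $\rho_0=r_0$.
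\end{proof}

\begin{Step}
Completion of the proof of Proposition \ref{central}.
\end{Step}

\begin{proof}
We claim that $A_0\cK\subseteq\cK$. Let $A\in\cK$, and choose $F_{b,b'}$ close to $A$ at a large scale $r$. Then choose $F_{a,a'}$ very close to $A_0$ at a scale $r_1$ that tends to infinity. By recurrence, there exists $g\in H$, bounded independently of $r_1$, such that $\psi_{a'g}$ is within distance $1$ of $\psi_b$ on the ball of radius $r^2$. The map $F_{ag,a'g}$ is still very close to $A_0$ at scale $r_1$. By Step \ref{epsreg}, it is close to $A_0$ at all scales comparable to $r$. At these scales, its composite with $F_{b,b'}$ is within bounded distance of $F_{ag,b'}$. So $F_{ag,b'}$ is close to $A_0A$. This proves the claim.

The identity therefore maximizes the norm $A\mapsto|A_0A|$ on $\cK$. So, after changing the inner product, Step \ref{epsreg} applies with the identity in the place of $A_0$. By \eqref{sublinear}, its hypothesis holds for every $F$ when $r_1$ is large enough. Letting $r_1\to\infty$, we obtain $p(e,r)+\ex(e,r)=O(r^{-b})$, uniformly in $F$. Then \eqref{drift}, with $\delta_0\to0$, shows that $\bar A(e,r)$ is within $O(r^{-b})$ of the identity. Since $u$ is coarsely Lipschitz, it follows that $u(\exp tX)=tX+O(t^{1-c})$. This contradicts \eqref{critical}.

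So every $S_i$ has class at most $2$. By Step \ref{cross}, all degrees of $\bd$ that exceed $K^+$ lie in $[2K,2K^+]$, and the vectors of $D$-weight greater than $K^+$ form the subspace $[U,U]$. Bracketing with an element of $\g$ raises the $D$-weight by at least $1$. Hence $[\g,U]\subseteq[U,U]$ and $[\g,[U,U]]=0$.
\end{proof}

\section{Construction of the homomorphism}\label{proof}
\setcounter{Step}{0}

We now prove Theorem \ref{general}. Fix $U$ as in Proposition \ref{central}, and let $\fc=[U,U]$. Among the ideals that contain $U$ and admit a reduction, choose a minimal one, $\m$.

\begin{Step}\label{hyers}
There exists $\theta\in(0,1)$ with the following property. If $\chi$ is a nonzero functional on $\m$ that vanishes on $[\g,\m]+U$, then $\chi(\xi_F(g))$ is not uniformly $O(R^\theta)$ for $|g|\le R$.
\end{Step}

\begin{proof}
The growth exponent takes only finitely many values as $\chi$ varies. So it suffices to rule out exponent $0$. In that case, let $\m'=\ker\chi$, which is an ideal. Modulo $M'=\exp\m'$, we have
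\[ \tilde\psi_a(hh')=\tilde\psi_a(h)\,\tilde\psi_a(h'), \]
up to a central error of size $(|h|+|h'|)^{o(1)}$, uniformly in $a$. Thus $\tilde\psi_a$ is a section, with subpolynomial defect, of the central extension $\widetilde H$ of $H$ by $\RR$ that is pulled back by $\pi$ from $G/M'$.

This extension splits. Otherwise, the central element $t$ would be a product of boundedly many commutators of elements of size $t^{O(1)}$. Commutators can be computed by using the section, so we would have $t\le t^{o(1)}$.

The section is therefore given by a function $\varphi\colon H\to\RR$ with subpolynomial defect. By the classical argument of Hyers, $\lim2^{-k}\varphi(h^{2^k})$ exists and is within $|h|^{o(1)}$ of $\varphi(h)$. The limit is a homomorphism, because $(hh')^n$ differs from $h^nh'^n$ by boundedly many commutators of polynomial size. Hence, modulo $M'$ and uniformly in $a$, the map $\psi_a$ is within $|h|^{o(1)}$ of a homomorphism $\pi_a$. These homomorphisms form a bounded family, and they are surjective because $\psi$ is coarsely onto.

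Write $\psi(h)M'=\pi_e(h)v(h)$. Two homomorphisms at subpolynomial distance are equal, since they are polynomial maps. So $\pi_a=v(a)^{-1}\pi_e\,v(a)$, and $v(a)^{-1}v(ah)$ is uniformly subpolynomial. Since the $\pi_a$ are bounded, $v$ is bounded modulo the centre of $G/M'$. After a bounded change of $\psi$, we may assume that $v$ is central, and that the span of $\log v(H)$ is as small as possible. This is a reduction modulo $\m'$, contrary to the choice of $\m$.
\end{proof}

\begin{Step}\label{algebra}
We have $[\m,[\n,\m]]+[\n,[\m,\m]]\subseteq\fc$. In particular, Theorem \ref{general}(\ref{aff}) holds.
\end{Step}

\begin{proof}
Let $\mu$ be a functional on $\m$ that vanishes on $\fc$. Call $(A,W)$ a \emph{$\mu$-pair} if $\mu\circ\bigl((\ad A)^2-\ad W\bigr)=0$ on $\m$. Take finitely many $\mu$-pairs, choose $\eta$ and $K^+-K$ smaller than $\theta$, and let $B$ be a minimal admissible box.

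A functional of $D$-weight less than $1$ vanishes on $[\g,\m]+U$. So Step \ref{hyers} shows that every nonzero functional on $\m$ has $D$-weight at least $\theta$. If the $D$-weight of $\mu$ exceeded $K^+$, then its leading term would satisfy \eqref{nu} and the hypothesis of Proposition \ref{shrink}, because $J\subseteq U+\fc$ and $[D,D]\subseteq R^{-\eps}D+J$. Then $\bd$ would have elements of degree $\eta<\theta$, which is impossible. So $\mu$ has $D$-weight at most $K^+$. This has two consequences.
\begin{enumerate}
\item[(a)] $\mu\circ\ad X_1\cdots\ad X_l$ vanishes on $\m$ if the $X_j$ include a $W$ or two of the $A$'s. Indeed, its $D$-weight is at most $K^+-K<\theta$.
\item[(b)] $\mu([[\g,W],\n])=0$. This follows from \eqref{inner}, since the vectors of $[\g,W]$ have $B$-weight at least $K+1$.
\end{enumerate}

Let $\mathfrak r=\{\,Y\in\m\mid\mu([Y,\m])=0\,\}$. For $Y\in\mathfrak r$, the pair $(0,Y)$ is a $\mu$-pair. So (b) shows that $\mu\circ(\ad A)^2$ vanishes on $\mathfrak r$, for every $A\in\n$. Since $\mathfrak r$ is the radical of the skew form $\mu([\,,\,])$ on $\m$, this functional equals $\mu\circ\ad W$ on $\m$, for some $W\in\m$. Thus every $A\in\n$ is the first member of a $\mu$-pair. By (a), we have $\mu([\n,[\n,\m]])=0$. Since $\m\subseteq\n$ and $\mu$ is arbitrary, the assertion follows.
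\end{proof}

\begin{Step}
There is a surjective homomorphism from $H$ to $G/\exp\fc$.
\end{Step}

\begin{proof}
By smoothing within cosets of $\exp\n$, we may assume the reduction $\psi'$ has bounded derivatives. Choose an ergodic invariant probability measure on the closure of its translates, with expectation $\EE$. The pullback of the Maurer--Cartan form is a $\g$-valued $1$-cochain $\omega$ on $\h$, whose coefficients are functions on this space. It satisfies $d\omega+\frac12[\omega,\omega]=0$. By \cite[Thm.~1.1]{AY}, the linear map $\EE\omega$ induces an isomorphism of the abelianizations.

From now on, work modulo $\fc$. Put $\fz=[\n,\m]$. This ideal lies in $[\g,\g]$ and contains $[\m,\m]$. By Step \ref{algebra}, it is central in $\m$, and $\n$ centralizes $[\m,\m]$. So $\h$ acts on $\fz$ and on $\n/\fz$ through $\pi$. Let $\nabla$ be the differential on cochains with values in these modules. Call a sequence \emph{small} if each of its derivatives is bounded by $2^{-k+o(k)}$.

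Modulo $\m$, we have $\omega=\pi+du$. The differences of convolutions of $u$ at consecutive dyadic scales are functions on our probability space. They give $du=-\sum_{k\ge0}dv_k$, where $|v_k|\le2^{o(k)}$, the sequence $dv_k$ is small, and $\EE v_k=0$. Choose a linear splitting $\n=\fu\oplus\m$, so that $v_k$ takes values in $\n$. Let $\omega_0=\omega$, and let $\omega_{k+1}$ be the gauge transform of $\omega_k$ by $\exp v_k$. Each $\omega_k$ is flat and has derivatives bounded by $2^{o(k)}$. Modulo $\m$, the sequence $\omega_k-\pi$ is small.

Since $[\g,\n]\subseteq\m$, the sequence $\omega_{k+1}-\omega_k-\nabla v_k$ is small modulo $\fz$. So $\omega_k-\sum_{j<k}\nabla v_j$ converges modulo $\fz$. Write the limit as $\bar\varphi+y$, where $\bar\varphi$ is constant and $\EE y=0$. Passing to the limit in the flatness equation shows that $\bar\varphi\colon\h\to\g/\fz$ is a homomorphism and that $\nabla y=0$. Since $\bar\varphi$ agrees with $\EE\omega$ on the abelianization, it suffices to lift $\bar\varphi$ to a homomorphism into $\g$.

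Let $\varphi$ be a linear lift, with curvature $\Theta\in Z^2(\h,\fz)$. We must show that $\Theta$ is a coboundary. With $\alpha_k=\omega_k-\varphi$, we have
\begin{equation}\label{MC}
\Theta+\partial\alpha_k+d_\varphi\alpha_k+\tfrac12[\alpha_k,\alpha_k]=0.
\end{equation}
Here $\partial$ differentiates the coefficients, and $d_\varphi$ is the algebraic differential twisted by $\varphi$. Note that $\EE\alpha_k\to0$ modulo $\fz$, and $[\alpha_k,\alpha_k]\to0$ modulo $[\m,\m]$. Taking expectations shows that $\Theta$ is a coboundary modulo $[\m,\m]$. So we may assume $\Theta$ takes values in $[\m,\m]$.

Let $\ell$ be a linear functional on $C^2(\h,\fz)$ that vanishes on the coboundaries. For a $1$-cochain $\alpha$ with values in $\n/\fz$, let $\alpha'$ be its component in $\m/\fz$, and put $\mathcal Q(\alpha)=\ell\bigl(\EE[\alpha',\alpha']\bigr)$. Let $y_k=y+\sum_{j<k}\nabla v_j$. By \eqref{MC},
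\[ \ell(\Theta)=-\tfrac12\lim_k\mathcal Q(y_k). \]

No nontrivial irreducible unitary representation of $H$ weakly contains the trivial one. So the identity operator on the $L^2$-functions of mean zero is a strong limit of invariant orthogonal projections $\Pi$ whose ranges have a spectral gap. The first cohomology of such a range vanishes \cite{Guichardet}. By induction, it also vanishes after tensoring with a finite-dimensional unipotent module. The spectral gap implies that $\sum\Pi v_k$ converges. So $\Pi y_k$ converges to a cocycle with values in $\m/\fz$, which must be a coboundary $\nabla\xi$. Since $[\nabla\xi,\nabla\xi]=\nabla[\xi,\nabla\xi]$, we have $\mathcal Q(\Pi y_k)\to0$.

We show that this convergence is uniform in $\Pi$. With $v=\Pi v_k$, we have
\[ \mathcal Q(\Pi y_{k+1})-\mathcal Q(\Pi y_k)=2\,\ell\bigl(\EE[d_\varphi v,y_k']\bigr)+\ell\bigl(\EE[d_\varphi v,d_\varphi v]\bigr). \]
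If $\alpha$ takes values in $\m$, then $[v,\alpha]$ takes values in $\fz$, so $\ell([d_\varphi v,\alpha])=-\ell([v,d_\varphi\alpha])$. The second term therefore vanishes, because $d_\varphi^2v=[\Theta,v]=0$. In the first term, we may replace $y'_k$ with the $\m$-component $\alpha_k'$ of $\alpha_k$, with a small error. Since $v$ centralizes $[\m,\m]$, \eqref{MC} then turns this term into $2\,\ell\bigl(\EE[v,\partial\alpha_k']\bigr)$, again with a small error. Integration by parts bounds this by $C\|\partial v_k\|_2\|\alpha_k\|_2\le2^{-k+o(k)}$.

Hence $|\mathcal Q(\Pi y_k)|\le2^{-k+o(k)}$, uniformly in $\Pi$. Letting $\Pi$ tend to the identity, we obtain $\mathcal Q(y_k)\to0$. So $\ell(\Theta)=0$ for every $\ell$, and $\Theta$ is a coboundary.
\end{proof}

This completes the proof of Theorem \ref{general}.

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{discrete}]
The subspace $U$ lies in the second centre of $\g$, so $\fc=0$. Thus $G$ is a quotient of $H$. Their dimensions are equal, by Pansu's theorem, so $G\cong H$. The corollary follows, because $\Gamma_i$ is a cocompact lattice in its Malcev completion $G_i$, and $Z_2(\Gamma_1)$ is a lattice in $Z_2(G_1)$.
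\end{proof}

\begin{proof}[Proof of Corollary \ref{three}]
By Theorem \ref{main}, we may assume $Z_2(G)$ is not abelian. Then its image in $G/[G,G]$ has codimension at most $1$. So $Z_2(G)$ has codimension at most $1$ in $G$, which implies that $[G,G]$ is central. Now Pansu's theorem applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{largest}]
A surjective homomorphism maps the second centre into the second centre. So the ideals whose quotients have abelian second centre are closed under intersection, and they all contain $\fc$. Let $G^\flat$ be the quotient by the smallest one. By Theorem \ref{general}, $G^\flat$ is a quotient of $H$, and hence of $H^\flat$. By symmetry, $H^\flat$ is a quotient of $G^\flat$. So $G^\flat\cong H^\flat$.
\end{proof}

\end{document}
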